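\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem*{qtheorem}{Theorem}
\newtheorem*{btheorem}{Black Box Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ical}{\mathcal I}
\newcommand{\jcal}{\mathcal J}
\newcommand{\dcal}{\mathcal D}
\newcommand{\pcal}{\mathcal P}
\newcommand{\ycal}{\mathcal Y}
\newcommand{\LL}{\mathbb L}
\newcommand{\oo}{\omega_1}
\newcommand{\oot}{\omega_2}
\newcommand{\nar}{\nrightarrow}
\newcommand{\subs}{\subseteq}
\newcommand{\setm}{\setminus}
\newcommand{\cat}{{}^\frown}
\newcommand{\tup}[1]{\langle #1\rangle}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ind}{\operatorname{ind}}
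\newcommand{\Col}{\operatorname{Col}}

\begin{document}

\title{Dense ideals and the partition calculus of $\omega_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, relative to a huge cardinal, it is consistent that GCH holds and
\[
\oot\to(\alpha,(\oo^2+n)_k)^2\quad\text{for all $\alpha<\oot$ and $n,k<\omega$.}
\]
This is best possible, because ZFC proves $\oot\nar(\oo^2+\omega)^2_2$. So we obtain the complete list of the consistent ordinary partition relations for pairs from $\oot$ with finitely many colours and with goals below $\oot$, and a single model satisfies all of them.

We also show that in this model, for every regular $\lambda$ and every cardinal $2\le\theta<\lambda$, the relation $\lambda^{++}\to(\alpha)^2_\theta$ holds if and only if $\alpha<(\lambda^+)^2+\lambda$.
\end{abstract}

\maketitle

\section{Introduction}

Erd\H os and Rado proved in \cite{ER} that CH implies $\oot\to(\oo+1)^2_\omega$. With finitely many colours one can go a little further: by Baumgartner, Hajnal and Todorcevic \cite{BHT}, CH implies $\oot\to(\oo+n)^2_k$ for all $n,k<\omega$. The next step does not follow even from GCH, since Hajnal forced a model of GCH with a colouring establishing $\oot\nar(\oo+\omega)^2_2$. Soukup \cite{So} presented Hajnal's argument and studied the colourings which establish relations of this kind.

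One cardinal lower there is no such obstacle: Baumgartner and Hajnal \cite{BH} proved that $\oo\to(\alpha)^2_k$ for all $\alpha<\oo$ and $k<\omega$. This leads to the following well known question, see \cite[Problem 1170]{Bl}, and \cite{HL} for the background:
{\em Is it consistent that $\oot\to(\alpha)^2_2$ for each $\alpha<\oot$?}
More generally, {\em which relations $\oot\to(\alpha_0,\dots,\alpha_{k-1})^2$ with $\alpha_i<\oot$ are consistent?}

Laver \cite{L} obtained the consistency of $\oot\to(\oo\cdot2+1,\alpha)^2$ for all $\alpha<\oot$ from a strongly saturated ideal. The best published result that we know is due to Foreman and Hajnal.

\begin{qtheorem}[\cite{FH}]
If CH holds and there is an $\aleph_1$-dense ideal on $\oo$, then $\oot\to(\oo^2+1,\alpha)^2$ for each $\alpha<\oot$.
\end{qtheorem}

This theorem concerns two colours, and it leaves even $\oot\to(\oo^2+2)^2_2$ undecided. We give a complete answer to the general question. In theorem \ref{tm:unbal} we show that two dense ideals yield
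\[
\oot\to(\alpha,(\oo^2+n)_k)^2\qquad\text{for all $\alpha<\oot$ and $n,k<\omega$,}
\]
and in corollary \ref{cor:zfc} we prove $\oot\nar(\oo^2+\omega)^2_2$ in ZFC. For balanced relations we find the exact bound at the double successor of every regular cardinal, see theorem \ref{tm:bal}.

Our notation is the usual one. The relation $\kappa\to(\alpha_i)^2_{i<\theta}$ holds iff for each $c:[\kappa]^2\to\theta$ there are $i<\theta$ and an {\em $i$-homogeneous} set of order type $\alpha_i$, that is, a set all of whose pairs have colour $i$. We write $(\beta)_k$ for $k$ goals equal to $\beta$. A colouring $c:[\kappa]^2\to\theta$ {\em establishes $\kappa\nar[\alpha]^2_\theta$} iff $c''[H]^2=\theta$ for each $H\subs\kappa$ of order type $\alpha$. Sums, products and powers in the goals are ordinal operations.

\begin{theorem}\label{tm:main}
If the existence of a huge cardinal is consistent, then so is GCH together with the following two statements.
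\begin{enumerate}[(1)]
\item If $2\le k<\omega$ and $2\le\alpha_i<\oot$ for $i<k$, then
\[
\oot\to(\alpha_0,\dots,\alpha_{k-1})^2\quad\text{iff}\quad
|\{i<k:\alpha_i\ge\oo^2+\omega\}|\le1.
\]
\item If $\lambda$ is regular and $2\le\theta<\lambda$ is a cardinal, then
\[
\lambda^{++}\to(\alpha)^2_\theta\quad\text{iff}\quad\alpha<(\lambda^+)^2+\lambda.
\]
\end{enumerate}
In both statements the implication from left to right is provable in ZFC.
\end{theorem}

The model is the one constructed by Eskew and Hayut \cite{EsH}, and we need no further forcing. We follow \cite{FH} in using a dense ideal to decide the colour between a long sequence and a later point, and \cite{BHT} in passing to a maximal set of available colours. There are two main additions. Our sequences are generic for a second ideal, so that one sequence carries homogeneous sets in all the available colours (lemmas \ref{lm:generic} and \ref{lm:full}). Moreover, a set of large order type need not be joined in one colour to many later points, and lemma \ref{lm:finite} replaces this missing polarized relation by finitely many alternatives. The negative result combines the walks of Todorcevic \cite{T} with a scale of functions.

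\section{On the Baumgartner--Hajnal theorem at $\oot$}

In this section $\lambda$ is any infinite cardinal, $\mu=\lambda^+$ and $\kappa=\lambda^{++}$.

\begin{theorem}\label{tm:neg}
If $2^\lambda=\mu$, then there is a colouring establishing $\kappa\nar[\mu^2+\lambda]^2_\mu$.
\end{theorem}

First we recall the walks from \cite{T}. Let $C_{\beta+1}=\{\beta\}$, and for limit $\beta<\kappa$ let $C_\beta$ be a club in $\beta$ of order type $\cf(\beta)$. For $\alpha<\beta$ the {\em walk} $\beta=\beta_0>\dots>\beta_r=\alpha$ is given by $\beta_{l+1}=\min(C_{\beta_l}\setm\alpha)$. Its {\em weights} are the ordinals $w_l=\otp(C_{\beta_l}\cap\alpha)<\mu$ for $l<r$. Put
\[
R(\alpha,\beta)=\bigl\{\max\{w_0,\dots,w_l\}:l<r\bigr\}.
\]
This finite set is an analogue of the lower trace used by Moore \cite{M}.

\begin{lemma}\label{lm:walk}
Assume that $\cf(\delta)=\mu$, $X\subs\kappa\setm(\delta+1)$, $|X|\le\lambda$ and $\tau<\mu$. Then for all sufficiently large $\alpha<\delta$ and for all $\beta\in X$,
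\[
R(\alpha,\beta)=R(\delta,\beta)\cup R(\alpha,\delta)\quad\text{and}\quad
\max\bigl(R(\delta,\beta)\cup\{\tau\}\bigr)<\min R(\alpha,\delta).
\]
\end{lemma}

\begin{proof}
If $\beta'>\delta$ occurs in the walk from an element of $X$ to $\delta$, then $|C_{\beta'}\cap\delta|\le\lambda$. So the union of all these sets $C_{\beta'}\cap\delta$ is bounded in $\delta$. If $\alpha<\delta$ is above it and $\beta\in X$, then the walk from $\beta$ to $\alpha$ is the walk from $\beta$ to $\delta$, with the same weights, followed by the walk from $\delta$ to $\alpha$. The first weight of the second part is $\otp(C_\delta\cap\alpha)$, which tends to $\mu$ as $\alpha$ tends to $\delta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{tm:neg}]
Fix a bijection $\ind:[\mu]^\lambda\to\mu$. By induction on $\beta<\kappa$ choose functions $g_\beta:\mu\to\mu$ such that, writing $g_J(\xi)=\{g_\alpha(\xi):\alpha\in J\}$, we have
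\begin{enumerate}[(G1)]
\item if $\alpha<\beta$, then $g_\alpha(\xi)<g_\beta(\xi)$ for all large $\xi<\mu$,
\item if $J\in[\beta]^\lambda$, then $|g_J(\xi)|=\lambda$ and $\ind(g_J(\xi))<g_\beta(\xi)$ for all large $\xi<\mu$.
\end{enumerate}
This is possible because (G1) gives $|g_J(\xi)|=\lambda$ for large $\xi$, and $g_\beta$ has to dominate eventually at most $\mu$ functions.

For each $\eta<\mu$ choose $d_\eta:\mu\to\mu$ such that
\begin{equation}\label{eq:d}
\eta\subs d_\eta''E\quad\text{for each $E\in[\mu]^\lambda$ with $\ind(E)<\eta$.}
\end{equation}
There are at most $\lambda$ pairs $\tup{E,\sigma}$ with $\ind(E),\sigma<\eta$, so we can pick distinct points for them, the point of $\tup{E,\sigma}$ from $E$, and send that point to $\sigma$.

A {\em step} of a finite set of ordinals is a pair $\tup{\xi,\eta}$ of consecutive elements, $\xi<\eta$. This step {\em catches} $\beta$ iff $g_\beta(\xi)\le\eta$. For $\alpha<\beta<\kappa$ let
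\[
c(\alpha,\beta)=d_\eta(g_\beta(\xi)),
\]
where $\tup{\xi,\eta}$ is the last step of $R(\alpha,\beta)$ which catches $\beta$. If there is no such step, let $c(\alpha,\beta)=0$.

Let $H\subs\kappa$ have order type $\mu^2+\lambda$, and let $\sigma<\mu$. We find a pair in $H$ of colour $\sigma$. Let $A$ be the initial segment of $H$ of type $\mu^2$, let $\delta=\sup A$, and let $I=H\setm(\delta+1)$. Then $|I|=\lambda$. Divide $A$ into consecutive pieces $A_\nu$, $\nu<\mu$, of type $\mu$. The ordinals $\sup A_\nu$ have cofinality $\mu$ and converge to $\delta$. By lemma \ref{lm:walk} and (G1) there is $\nu$ such that, for $\gamma=\sup A_\nu$ and $\xi^*=\max R(\gamma,\delta)$,
\[
|g_I(\xi^*)|=\lambda\quad\text{and}\quad\max R(\gamma,\beta)=\xi^*\text{ for all }\beta\in I.
\]

Choose consecutive sets $J_0,J_1,\dots\subs A\setm(\gamma+1)$ of type $\lambda$. Put $J=\bigcup_{n<\omega}J_n$ and $y_n=\min J_{n+1}$. Fix $\tau<\mu$ above $\sigma$, $\sup g_I(\xi^*)$ and $\ind(g_I(\xi^*))$ such that for each $\xi\ge\tau$
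\begin{enumerate}[(i)]
\item the map $y\mapsto g_y(\xi)$ is strictly increasing on $J\cup I$,
\item $\ind(g_{J_n}(\xi))<g_{y_n}(\xi)$ for each $n<\omega$.
\end{enumerate}
By lemma \ref{lm:walk} there is $x\in A_\nu$ such that $\min R(x,\gamma)>\tau$ and, for each $y\in J\cup I$, the set $R(x,y)$ consists of $R(\gamma,y)$ followed by $R(x,\gamma)$.

\smallskip\noindent{\bf Case 1:} {\em Some step of $R(x,\gamma)$ catches every element of $J$.}

Let $\tup{\xi,\eta}$ be the last such step. By (i), each of the finitely many later steps catches only a bounded subset of $J$. So there is $n$ such that no later step catches any element of $J_n$. Then $c(x,y)=d_\eta(g_y(\xi))$ for all $y\in J_n$. By (ii), $\ind(g_{J_n}(\xi))<g_{y_n}(\xi)\le\eta$. Since $\sigma<\eta$, \eqref{eq:d} gives $y\in J_n$ with $c(x,y)=\sigma$.

\smallskip\noindent{\bf Case 2:} {\em No step of $R(x,\gamma)$ catches every element of $J$.}

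By (i), no step of $R(x,\gamma)$ catches any element of $I$. Let $\eta=\min R(x,\gamma)$. For each $\beta\in I$ the pair $\tup{\xi^*,\eta}$ is a step of $R(x,\beta)$, and it catches $\beta$ because $g_\beta(\xi^*)<\tau<\eta$. So it is the last such step, and $c(x,\beta)=d_\eta(g_\beta(\xi^*))$. Since $\ind(g_I(\xi^*)),\sigma<\eta$, \eqref{eq:d} gives $\beta\in I$ with $c(x,\beta)=\sigma$.
\end{proof}

\begin{corollary}\label{cor:zfc}
For each infinite cardinal $\lambda$ we have $\lambda^{++}\nar((\lambda^+)^2+\lambda)^2_2$.
\end{corollary}

\begin{proof}
If $2^\lambda=\lambda^+$, compose the colouring of theorem \ref{tm:neg} with a map from $\lambda^+$ onto $2$. Otherwise $\lambda^{++}\le2^\lambda$, and we can use Sierpi\'nski's theorem $2^\lambda\nar(\lambda^+)^2_2$, see \cite{HL}.
\end{proof}

\section{Colourings and dense ideals}

In this section $\lambda$ is regular, $\mu=\lambda^+$ and $\kappa=\lambda^{++}$. Ideals are proper and contain the singletons. A poset is {\em $\mu$-closed} iff its decreasing sequences of length less than $\mu$ have lower bounds.

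\begin{definition}
Let $(*)_\lambda$ be the conjunction of the following statements:
\begin{enumerate}[(a)]
\item $\lambda^{<\lambda}=\lambda$ and $2^\lambda=\mu$,
\item there is a $\mu$-complete ideal $\ical$ on $\mu$ such that the nonzero elements of $\pcal(\mu)/\ical$ have a dense subset isomorphic to $\tup{{}^{<\lambda}\mu,\supseteq}$,
\item there is a $\kappa$-complete ideal $\jcal$ on $\kappa$ such that the nonzero elements of $\pcal(\kappa)/\jcal$ have a $\mu$-closed dense subset.
\end{enumerate}
\end{definition}

\begin{theorem}\label{tm:bal}
If $(*)_\lambda$ holds, then $\kappa\to(\mu^2+\zeta)^2_\theta$ for all $\zeta,\theta<\lambda$.
\end{theorem}

\begin{theorem}\label{tm:unbal}
If $(*)_\lambda$ holds, then $\kappa\to(\alpha,(\mu^2+n)_k)^2$ for all $\alpha<\kappa$ and $n,k<\omega$.
\end{theorem}

The two proofs share most of their preparation. Assume $(*)_\lambda$, and fix $\theta<\lambda$ and $c:[\kappa]^2\to\theta$. For $x<\kappa$ and $i<\theta$ put
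\[
U_i(x)=\{y<\kappa:x<y\text{ and }c(x,y)=i\}.
\]

By (b) there are sets $D_s\subs\mu$, $s\in{}^{<\lambda}\mu$, which are not in $\ical$, such that every subset of $\mu$ outside $\ical$ includes some $D_s$ modulo $\ical$. Each level of the tree has size at most $\mu$ and $\ical$ is $\mu$-complete. So, changing these sets level by level modulo $\ical$, we can arrange that $D_t\subs D_s$ for $s\subs t$, and that $D_s\cap D_t=\emptyset$ for incomparable $s$ and $t$.

A subset of $\kappa$ is {\em positive} iff it is not in $\jcal$. Let $\dcal$ be the family of the sets whose classes belong to the dense set given by (c). Then every positive set includes an element of $\dcal$, and $\tup{\dcal,\subs}$ is $\mu$-closed.

Let $\chi=(2^\kappa)^+$. A {\em model} is an elementary submodel $M$ of $H(\chi)$ such that $|M|=\mu$, $[M]^{\le\lambda}\subs M$ and $c,\ical,\jcal,\dcal,\tup{D_s:s\in{}^{<\lambda}\mu}\in M$. Then $\mu\subs M$, every element of $M$ of size at most $\mu$ is a subset of $M$, and $\gamma_M=M\cap\kappa$ is an ordinal. Since $\mu^\lambda=\mu$, any $\mu$ elements of $H(\chi)$ lie in a model, which can be chosen closed under any given finitary function on $H(\chi)$.

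A {\em frame} is a pair $\tup{M,a}$, where $M$ is a model and $a\in\dcal\cap M$. Put
\[
Q(M,a)=\{b\in\dcal\cap M:b\subs a\}.
\]
This poset is $\mu$-closed, and every positive subset of $a$ which belongs to $M$ includes an element of it.

\begin{lemma}\label{lm:generic}
For each frame $\tup{M,a}$ there are $f:\mu\to\gamma_M$ and a family $\vec a=\tup{a_s:s\in{}^{<\lambda}\mu}$ in $Q(M,a)$ such that $a_t\subs a_s$ for $s\subs t$, and
\[
D_s\cap f^{-1}b\notin\ical\quad\text{for all $s\in{}^{<\lambda}\mu$ and $b\in Q(M,a_s)$.}
\]
\end{lemma}

\begin{proof}
Let $a_\emptyset=a$, let $\tup{a_{s\cat\nu}:\nu<\mu}$ list $Q(M,a_s)$, and take lower bounds in $Q(M,a)$ at limit levels. For $\xi<\mu$ the set $\{s:\xi\in D_s\}$ is a chain of size at most $\lambda$. Let $f(\xi)$ be the least element of some lower bound in $Q(M,a)$ of $\{a_s:\xi\in D_s\}$. Then $D_s\subs f^{-1}a_s$ for all $s$. If $b\in Q(M,a_s)$, then $b=a_{s\cat\nu}$ for some $\nu$, and so $D_{s\cat\nu}\subs D_s\cap f^{-1}b$.
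\end{proof}

\begin{definition}
A {\em block} is a quadruple $B=\tup{M,f,\vec a,s}$, where $f$ and $\vec a$ are as in lemma \ref{lm:generic} for some frame $\tup{M,a}$, and $s\in{}^{<\lambda}\mu$. We write $M_B=M$, $\gamma_B=\gamma_M$ and $a_B=a_s$, and we put
\[
Y_i(B)=\bigl\{y\in\kappa\setm\gamma_B:\{\xi\in D_s:c(f(\xi),y)\ne i\}\in\ical\bigr\}.
\]
We write $B'\le B$ iff $B'=\tup{M,f,\vec a,t}$ for some $t\supseteq s$. For $A\subs\kappa$ let
\[
\Sigma(B,A)=\{i<\theta:A\cap Y_i(B)\text{ is positive}\}.
\]
\end{definition}

If a model contains $B$, then it contains every $B'\le B$ and the sets $Y_i(B')$, and it includes $M_B$.

\begin{obs}\label{obs:block}
Let $B$ be a block.
\begin{enumerate}[(a)]
\item If $b\in M_B$ is a positive subset of $a_B$ and $S\in[Y_i(B)]^{\le\lambda}$, then there is $x\in b\cap M_B$ with $S\subs U_i(x)$.
\item If $B'\le B$, then $a_{B'}\subs a_B$ and $Y_i(B)\subs Y_i(B')$. A decreasing sequence of fewer than $\lambda$ blocks has a lower bound.
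\item If $y\in\kappa\setm\gamma_B$ and $y\notin Y_i(B)$, then $y\in Y_j(B')$ for some $j\ne i$ and $B'\le B$.
\end{enumerate}
\end{obs}

\begin{proof}
For (a), $D_s\cap f^{-1}b\notin\ical$, and each $y\in S$ excludes only a subset of it which is in $\ical$. Part (b) is clear. For (c), there is $j\ne i$ such that $\{\xi\in D_s:c(f(\xi),y)=j\}$ is not in $\ical$. This set includes $D_t$ modulo $\ical$ for some $t\supseteq s$.
\end{proof}

\begin{lemma}\label{lm:full}
There are a positive set $A^*$ and $\Sigma\subs\theta$ with the following property. For each positive $A\subs A^*$ and each $K\in[H(\chi)]^{\le\mu}$ there is a block $B$ such that $K\subs M_B$ and
\begin{equation}\label{eq:full}
a_B\subs A\quad\text{and}\quad\Sigma(B',A)=\Sigma(B',A^*)=\Sigma\text{ for all }B'\le B.
\end{equation}
\end{lemma}

\begin{proof}
The set $\Sigma(B,A)$ can only grow if $B$ decreases or $A$ increases. Say that $B$ is {\em settled for $A$} iff $\Sigma(B',A)=\Sigma(B,A)$ for all $B'\le B$. Below any block there is one which is settled for $A$: go through the colours $i<\theta$, and whenever possible pass to a smaller block $B'$ with $i\in\Sigma(B',A)$.

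Assume that the lemma fails. Let $\tup{\Sigma_l:l<\lambda}$ list each subset of $\theta$ cofinally often. Choose a decreasing sequence $\tup{A_l:l<\lambda}$ in $\dcal$ and sets $K_l$ such that $A_{l+1}$ and $K_l$ witness that the pair $A_l$, $\Sigma_l$ does not have the required property. (A witness remains a witness if we shrink it into $\dcal$.) By lemma \ref{lm:generic} there is a block $B$ with $a_B\subs\bigcap_lA_l$ and $\bigcup_lK_l\subs M_B$. Choose a decreasing sequence $\tup{B_l:l<\lambda}$ below $B$ such that $B_l$ is settled for $A_l$. If $l<l'$, then
\[
\Sigma(B_{l'},A_{l'})\subs\Sigma(B_{l'},A_l)=\Sigma(B_l,A_l).
\]
Since $\theta<\lambda$, the sets $\Sigma(B_l,A_l)$ are eventually constant. So there is $l$ with $\Sigma(B_{l+1},A_{l+1})=\Sigma(B_l,A_l)=\Sigma_l$. Then $\Sigma(B',A_{l+1})=\Sigma(B',A_l)=\Sigma_l$ for all $B'\le B_{l+1}$, contrary to the choice of $A_{l+1}$ and $K_l$.
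\end{proof}

Fix such $A^*$ and $\Sigma$. A block is {\em full in $A$} iff it satisfies \eqref{eq:full}. In this case every smaller block is full in $A$, and $B$ is full in $A'$ whenever $A\subs A'\subs A^*$.

\begin{lemma}\label{lm:rich}
If $i\in\Sigma$ and $A\subs A^*$ is positive, then the set
\[
Z_i(A)=\{x\in A:A\cap U_i(x)\in\jcal\}
\]
belongs to $\jcal$.
\end{lemma}

\begin{proof}
Otherwise let $B$ be full in $Z=Z_i(A)$. Since $\jcal$ is $\kappa$-complete, there is $y\in Z\cap Y_i(B)$ outside $\bigcup\{A\cap U_i(x):x\in Z\cap\gamma_B\}$. By observation \ref{obs:block}(a) we have $y\in U_i(x)$ for some $x\in a_B\cap\gamma_B\subs Z\cap\gamma_B$, a contradiction.
\end{proof}

Next we describe the configurations from which the homogeneous sets will be extracted.

\begin{definition}
A {\em cell} is a triple $\tup{M,a,Y}$, where $\tup{M,a}$ is a frame, $a\subs A^*$ and $Y\subs\kappa$. It is {\em $(i,X)$-good} iff for all $b\in Q(M,a)$ and $S\in[Y]^{\le\lambda}$ there is $x\in X\cap b\cap M$ with $S\subs U_i(x)$.

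For a set $L$ of cells and $Z\subs\kappa$ let $L[Z]=\{\tup{M,a,Y}\in L:Z\subs Y\}$. By induction on $\rho<\kappa$ we define when a frame $\tup{M,a}$ with $a\subs A^*$ is a {\em $\rho$-witness for $L$}.
\begin{enumerate}[(a)]
\item It is a $0$-witness iff $\tup{M,a,Y}\in L$ for some $Y$.
\item For $\rho>0$, it is a $\rho$-witness iff for all $b\in Q(M,a)$ and $\rho'<\rho$ there are $e\in Q(M,b)$ and a $\rho'$-witness $\tup{M',a'}$ for $L[e\cap M]$ such that $a'\subs b$ and $\gamma_{M'}<\min e$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lm:build}
Assume that $i\in\Sigma$, $X\subs\kappa$, and $L$ is a set of $(i,X)$-good cells which has a $\rho$-witness. Then $X$ includes an $i$-homogeneous set of order type $\mu^{1+\rho}$.
\end{lemma}

\begin{proof}
We use the following subtree of ${}^{<\omega}\mu$. Each of its nodes is either {\em terminal} or {\em inner}, and an inner node $u$ has a rank $\rho_u$. The root is inner and has rank $\rho$. An inner node $u$ has all the successors $u\cat\nu$, $\nu<\mu$. If $\rho_u>0$, they are inner nodes of smaller rank, and each rank below $\rho_u$ occurs $\mu$ times among them. If $\rho_u=0$, they are terminal. Write $t\prec t'$ iff $t$ and $t'$ are incomparable and $t$ is lexicographically smaller. By induction on $\rho$, the terminal nodes are well ordered by $\prec$ in type at least $\mu^{1+\rho}$. So it is enough to find points $x_t\in X$, for the terminal nodes $t$, such that $t\prec t'$ implies $x_{t'}\in U_i(x_t)$.

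We treat the nodes in $\mu$ steps, ordered first by their largest entry, then by length, and then lexicographically. Thus $u$ is treated before $u\cat\nu$, and $u\cat\nu$ before $u\cat\nu'$ for $\nu<\nu'$. An inner node $u$ receives a set $L_u\subs L$ and a $\rho_u$-witness $\tup{M_u,a_u}$ for $L_u$. We write $\gamma_u=\gamma_{M_u}$. From then on $u$ carries a {\em current set} $b_u\in Q(M_u,a_u)$. This set is $a_u$ at first, it only shrinks, and at limit steps it is replaced by a lower bound of its earlier values. We maintain the following condition for the treated nodes:
\begin{itemize}
\item[($\circ$)] if $t$ is terminal, $u$ is inner, and $u\subs t$ or $t\prec u$, then $b_u\subs U_i(x_t)$.
\end{itemize}
The root receives $L$ and the given witness.

\smallskip\noindent{\bf Treating an inner node $v=u\cat\nu$.}
Choose $e_v\in Q(M_u,b_u)$ and a $\rho_v$-witness $\tup{M_v,a_v}$ for $L_v=L_u[e_v\cap M_u]$ such that $a_v\subs b_u$ and $\gamma_v<\min e_v$. Then replace $b_u$ by $e_v$. Note that $\gamma_v<\min e_v<\gamma_u$. If $t\prec v$, then $u\subs t$ or $t\prec u$, so ($\circ$) is preserved.

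\smallskip\noindent{\bf Treating a terminal node $t=w\cat\nu$.}
Fix $Y$ with $\tup{M_w,a_w,Y}\in L_w$. Let $\Gamma$ be the set of the treated nodes $r$ such that $r\subsetneq w$ or $w\prec r$. Then $|\Gamma|\le\lambda$.

\smallskip\noindent{\bf Claim:} {\em If $r\in\Gamma$ is terminal, then $x_r\in Y$. If $r\in\Gamma$ is inner, then $b_r\cap M_r\subs Y$ and $\gamma_w<\gamma_r$.}

\smallskip
Indeed, let $u$ be the longest common initial segment of $r$ and $w$, and let $v\subs w$ be a successor of $u$. Since $L_w\subs L_v$, we have $e_v\cap M_u\subs Y$. If $r=u$, then $b_r\subs e_v$. Otherwise $r$ extends a successor $v'$ of $u$ which was treated after $v$, so $a_{v'}\subs e_v$. The sets and points attached to $v'$ and to its extensions lie in $a_{v'}$, and the ordinals $\gamma$ decrease along branches. Hence in both cases $x_r\in e_v\cap M_u$, respectively $b_r\subs e_v$ and $\gamma_r\le\gamma_u$. Finally, for inner $r$ we have $\gamma_w\le\gamma_v<\min e_v\le\min b_r<\gamma_r$. This proves the claim.

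\smallskip
For each inner $r\in\Gamma$ the set
\[
E_r=\bigcup\{b_r\cap U_i(x):x<\gamma_w\text{ and }b_r\cap U_i(x)\in\jcal\}
\]
belongs to $\jcal\cap M_r$. Pick $y_r\in(b_r\setm E_r)\cap M_r$. Then $y_r\in Y$ by the claim. By lemma \ref{lm:rich} there is $b\in Q(M_w,b_w)$ disjoint from $Z_i(b_w)$. The cell $\tup{M_w,a_w,Y}$ is $(i,X)$-good, so we can choose $x_t\in X\cap b\cap M_w$ such that $U_i(x_t)$ contains $y_r$ for each inner $r\in\Gamma$ and $x_r$ for each terminal $r\in\Gamma$.

For each inner $r\in\Gamma$ the set $b_r\cap U_i(x_t)$ is positive, because it contains $y_r\notin E_r$. It is also positive for $r=w$, because $x_t\notin Z_i(b_w)$. In both cases it belongs to $M_r$, and we replace $b_r$ by an element of $\dcal\cap M_r$ included in it. This preserves ($\circ$).

Let $t'$ be a terminal node treated before $t$. If $t\prec t'$, then $t'\in\Gamma$, and so $x_{t'}\in U_i(x_t)$. If $t'\prec t$, then $w\subs t'$ or $t'\prec w$, and so $x_t\in U_i(x_{t'})$ by ($\circ$).
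\end{proof}

\begin{definition}
A {\em pattern} is a function $v$ into $\theta$ with $\dom v\in[\kappa]^{\le\lambda}$. A block $B$ {\em matches} $v$ iff $y\in Y_{v(y)}(B)$ for all $y\in\dom v$. Let $\tup{N,a}$ be a frame with $a\subs A^*$. A set $b\in Q(N,a)$ {\em omits} $v$ (in $N$) iff no block $B\in N$ is full in $b$ and matches $v$. The frame {\em realizes} $v$ iff no element of $Q(N,a)$ omits $v$.
\end{definition}

If $b$ omits $v$, then so does every element of $Q(N,b)$.

\begin{lemma}\label{lm:realize}
\begin{enumerate}[(a)]
\item For each positive $A\subs A^*$ there is a frame $\tup{N,a}$ with $a\subs A$ and $A^*\in N$ which realizes the empty pattern.
\item Let $V$ be a set of at most $\lambda$ patterns, none of which is realized by any $\tup{N,b}$ with $b\in Q(N,a)$. Then some $b\in Q(N,a)$ omits every element of $V$.
\item If $i\in\Sigma$, $T$ is $i$-homogeneous and some frame realizes the pattern $T\times\{i\}$, then there is an $i$-homogeneous set of type $\mu^2+\otp(T)$.
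\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $a\in\dcal$ with $a\subs A$. Let $N$ contain $a$ and $A^*$, and let it be closed under a function which assigns to each positive $b\subs A^*$ a block full in $b$. Part (b) holds because $Q(N,a)$ is $\mu$-closed.

For (c), let $\tup{N,a}$ realize $T\times\{i\}$. Put $X=\{x:T\subs U_i(x)\}$ and
\[
L=\{\tup{M_B,a_B,Y_i(B)}:B\text{ is a block, }a_B\subs A^*\text{ and }T\subs Y_i(B)\}.
\]
These cells are $(i,X)$-good by observation \ref{obs:block}(a). Given $b\in Q(N,a)$, choose $B\in N$ which is full in $b$ and satisfies $T\subs Y_i(B)$. Since $b\cap Y_i(B)$ is positive, there is $e\in Q(N,b)$ with $e\subs Y_i(B)\setm(\gamma_B+1)$. Then $\tup{M_B,a_B}$ is a $0$-witness for $L[e\cap N]$. So $\tup{N,a}$ is a $1$-witness for $L$. By lemma \ref{lm:build} there is an $i$-homogeneous $H\subs X$ of type $\mu^2$, and $H\cup T$ is as required.
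\end{proof}

\begin{proof}[Proof of theorem \ref{tm:bal}]
We show that there is an $i$-homogeneous set of type $\mu^2+\zeta$ for some $i\in\Sigma$. Assume that there is none. Fix $\tup{N,a}$ as in lemma \ref{lm:realize}(a).

For $u\in{}^{<\lambda}\Sigma$ we choose $A_u\in\dcal$ and $y_u\in A_u$. Let $A_\emptyset\subs A^*\setm\bigcup(\jcal\cap N)$. Given $A_u$, use lemma \ref{lm:rich} to pick $y_u\in A_u\setm\bigcup_{i\in\Sigma}Z_i(A_u)$, and let $A_{u\cat i}\subs A_u\cap U_i(y_u)$. At limit levels take lower bounds. Then
\begin{equation}\label{eq:tree}
y_{u'}\in U_i(y_u)\quad\text{whenever $u\cat i\subs u'$.}
\end{equation}

Let $V$ be the set of the patterns $T\times\{i\}$, where $i\in\Sigma$ and $T$ is an $i$-homogeneous subset of $\{y_u:u\in{}^{<\lambda}\Sigma\}$ of type $\zeta$. Then $|V|\le\lambda$. By lemma \ref{lm:realize}(c) and (b), some $b\in Q(N,a)$ omits every element of $V$. Let $B\in N$ be full in $b$.

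By observation \ref{obs:block}(b) and (c) we can choose, by induction on $l<\lambda$, decreasing blocks $B_l\le B$ and colours $w(l)$ such that $y_{w\restriction l}\in Y_{w(l)}(B_l)$. Here $w(l)\in\Sigma$, so the induction can continue. Indeed, $A^*\cap Y_{w(l)}(B_l)$ belongs to $N$ and meets $A_\emptyset$, so it is positive.

Some $i\in\Sigma$ is the value of $w$ at $\lambda$ many places. Let $E$ consist of the first $\zeta$ of them, and let $T=\{y_{w\restriction l}:l\in E\}$. By \eqref{eq:tree} we have $T\times\{i\}\in V$. But for large $l<\lambda$ the block $B_l\in N$ is full in $b$ and matches $T\times\{i\}$, a contradiction.
\end{proof}

Theorem \ref{tm:unbal} needs three more lemmas. The first one says that witnesses survive finite partitions.

\begin{lemma}\label{lm:part}
Let $\tup{M,a}$ be a $\rho$-witness for $L$.
\begin{enumerate}[(a)]
\item It is a $\rho$-witness for some subset of $L$ of size at most $\mu$.
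\item Let $L_0,\dots,L_{m-1}$ be sets of cells. Assume that for each $\tup{N,b,Y}\in L$ some $L_j$ contains a cell $\tup{N,b',Y'}$ with $b'\subs b$ and $Y\subs Y'$. Then there are $j<m$ and $a'\in Q(M,a)$ such that $\tup{M,a'}$ is a $\rho$-witness for $L_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are proved by induction on $\rho$, and both are trivial for $\rho=0$. Note that a witness for a set of cells is a witness for every larger set. Part (a) follows, as the definition of a $\rho$-witness involves only $\mu$ pairs $\tup{b,\rho'}$.

For (b), call $\tup{b,\rho'}\in Q(M,a)\times\rho$ {\em bad for $j$} iff there are no $e\in Q(M,b)$ and $\rho'$-witness $\tup{M',a'}$ for $L_j[e\cap M]$ with $a'\subs b$ and $\gamma_{M'}<\min e$. A bad pair remains bad if we shrink $b$. It also remains bad if we increase $\rho'$, because a witness $\tup{M',a'}$ yields, for each smaller rank, a witness $\tup{M'',a''}$ with $a''\subs a'$ and $\gamma_{M''}<\gamma_{M'}$. So if the conclusion fails, then in $m$ steps we find a pair $\tup{b,\rho'}$ which is bad for every $j$. Take $e\in Q(M,b)$ and a $\rho'$-witness $\tup{M',a'}$ for $L[e\cap M]$ with $a'\subs b$ and $\gamma_{M'}<\min e$. The inductive hypothesis, applied to $L[e\cap M]$ and the sets $L_j[e\cap M]$, gives a contradiction.
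\end{proof}

From now on $1\le n,k<\omega$ and $\theta=k+1$, and we assume that
\begin{equation}\label{eq:none}
\text{for $i\ne0$ there is no $i$-homogeneous set of type $\mu^2+n$.}
\end{equation}
A frame {\em tolerates} a set $Y\subs\kappa$ iff it realizes $S\times\{0\}$ for every $S\in[Y]^{\le\lambda}$. Let $\LL$ be the set of the cells $\tup{N,a,Y}$ such that $|Y|\le\mu$ and $\tup{N,a}$ tolerates $Y$. By observation \ref{obs:block}(a), these cells are $(0,\kappa)$-good.

The next lemma is the key step. It is essential that the same finite family works for $\mu$ cells at once.

\begin{lemma}\label{lm:finite}
Let $L\in[\LL]^{\le\mu}$ and let $A\subs A^*$ be positive. Then there is a finite family $\ycal$ of positive subsets of $A$ such that for each $\tup{N,a,Y}\in L$ there are $Y'\in\ycal$ and $a'\in Q(N,a)$ for which $\tup{N,a'}$ tolerates $Y\cup Y'$.
\end{lemma}

\begin{proof}
For a frame $\tup{N,b}$ with $b\subs A^*$, a pattern $v$ and a colour $i$, let $P(N,b,v,i)$ be the set of those $y\in\kappa\setm\dom v$ for which $v\cup\{\tup{y,i}\}$ is realized by $\tup{N,b'}$ for some $b'\in Q(N,b)$.

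Let $W$ be the finite tree of the sequences of length less than $kn$ from $\Sigma\setm\{0\}$. For $u\in W$ we define a positive set $A_u$, an ordinal $\delta_u<\kappa$, a block $B_u$ and a set $Y_u$. Let $A_\emptyset=A$, and choose $\delta_\emptyset$ such that $\gamma_N\cup Y\subs\delta_\emptyset$ for all $\tup{N,a,Y}\in L$. Given $A_u$ and $\delta_u$, consider the sets $P(N,b,v,i)$, where $N$ is the model of a cell in $L$ and $\dom v\subs\delta_u$. There are at most $\mu$ of them. By lemma \ref{lm:full} there is a block $B_u$, full in $A_u$, such that $M_u=M_{B_u}$ contains $\delta_u$ and all these sets. Put
\[
Y_u=a_{B_u}\setm\bigcup(\jcal\cap M_u),\qquad
A_{u\cat i}=A_u\cap Y_i(B_u),\qquad\delta_{u\cat i}=\gamma_{B_u}.
\]
Each $Y_u$ is a positive subset of $A_u\setm\gamma_{B_u}$. We show that $\ycal=\{Y_u:u\in W\}$ works.

Assume that $\tup{N,a,Y}\in L$ is a counterexample. Then for each $u\in W$, every element of $Q(N,a)$ includes one which omits $S\times\{0\}$ for some $S\in[Y\cup Y_u]^{\le\lambda}$. Since $W$ is finite, we can find $b_0\in Q(N,a)$, $S^*\in[Y]^{\le\lambda}$ and $S_u\in[Y_u]^{\le\lambda}$ such that
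\begin{equation}\label{eq:omit}
b_0\text{ omits }(S^*\cup S_u)\times\{0\}\text{ for every }u\in W.
\end{equation}
Let $v_0=S^*\times\{0\}$. This pattern is realized by $\tup{N,b_0}$.

By induction on $r<kn$ we choose $i_r\in\Sigma\setm\{0\}$, $\beta_r<\kappa$ and $b_{r+1}\in Q(N,b_r)$. Writing $u_r=\tup{i_0,\dots,i_{r-1}}$ and $v_{r+1}=v_r\cup\{\tup{\beta_r,i_r}\}$, we require that
\begin{enumerate}[(i)]
\item $\tup{N,b_{r+1}}$ realizes $v_{r+1}$,
\item $\beta_r\in M_{u_r}\setm\dom v_r$, and $\beta_r\in U_{i_l}(\beta_l)$ for $l<r$,
\item $S_{u'}\subs U_{i_r}(\beta_r)$ whenever $u_{r+1}\subs u'\in W$.
\end{enumerate}
Assume that we have arrived at step $r$, and put $u=u_r$. Note that $\dom v_r\subs\delta_u$.

\smallskip\noindent{\bf Claim:} {\em There are $y\in S_u$ and $i\ne0$ with $y\in P(N,b_r,v_r,i)$.}

\smallskip
Otherwise, by lemma \ref{lm:realize}(b), some $b\in Q(N,b_r)$ omits $v_r\cup\{\tup{y,i}\}$ for all $y\in S_u$ and $i\ne0$. Let $B\in N$ be a block which is full in $b$ and matches $v_r$. Every $B'\le B$ has the same three properties, so $S_u\cap Y_i(B')=\emptyset$ for $i\ne0$. Since $S_u$ lies above $\gamma_N$, observation \ref{obs:block}(c) gives $S_u\subs Y_0(B)$. Thus $B$ matches $(S^*\cup S_u)\times\{0\}$, contrary to \eqref{eq:omit}. This proves the claim.

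\smallskip
Fix such $y$ and $i$, and put $i_r=i$ and
\[
P=a_{B_u}\cap P(N,b_r,v_r,i)\cap\bigcap_{l<r}U_{i_l}(\beta_l).
\]
Then $P\in M_u$, and $y\in P$ by (iii) for the earlier steps. As $y\in Y_u$, the set $P$ is positive. It is covered by the sets $A^*\cap Y_i(B)$, where $B\in N$ is full in $A^*$. One of these at most $\mu$ sets is positive, so $i\in\Sigma$.

If $u\cat i\subs u'\in W$, then $S_{u'}\subs A_{u\cat i}\subs Y_i(B_u)$. So observation \ref{obs:block}(a) gives $\beta_r\in P\cap M_u$ satisfying (iii). Since $\beta_r\in P$, condition (ii) holds, and there is $b_{r+1}$ satisfying (i). This completes the induction.

Some $i\in\Sigma\setm\{0\}$ occurs at least $n$ times among the $i_r$. By (ii) the set $T=\{\beta_r:i_r=i\}$ is $i$-homogeneous, and by (i) the frame $\tup{N,b_{kn}}$ realizes $T\times\{i\}$. Now lemma \ref{lm:realize}(c) contradicts \eqref{eq:none}.
\end{proof}

\begin{lemma}\label{lm:witness}
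For each $\rho<\kappa$ and each positive $A\subs A^*$ there is a $\rho$-witness $\tup{M,a}$ for $\LL$ with $a\subs A$.
\end{lemma}

\begin{proof}
We use induction on $\rho$. If $\tup{N,a}$ is given by lemma \ref{lm:realize}(a), then $\tup{N,a,\emptyset}\in\LL$. This settles the case $\rho=0$. Let $\rho>0$.

\smallskip\noindent{\bf Claim:} {\em For each positive $b\subs A^*$ and $\rho'<\rho$ there is $e\in\dcal$, $e\subs b$, such that for every $Z\in[e]^{\le\mu}$ the set $\LL[Z]$ has a $\rho'$-witness $\tup{M',a'}$ with $a'\subs b$ and $\gamma_{M'}<\min e$.}

\smallskip
Indeed, by the inductive hypothesis and lemma \ref{lm:part}(a), some $L\in[\LL]^{\le\mu}$ has a $\rho'$-witness $\tup{M',a_0}$ with $a_0\subs b$. Apply lemma \ref{lm:finite} to $L$ and $b\setm(\gamma_{M'}+1)$ to get $\ycal$. For $Y'\in\ycal$ let
\[
L_{Y'}=\{\tup{N,a,Y}\in\LL:\tup{N,a}\text{ tolerates }Y\cup Y'\}.
\]
By lemma \ref{lm:part}(b) there are $Y'\in\ycal$ and $a_1\subs a_0$ such that $\tup{M',a_1}$ is a $\rho'$-witness for $L_{Y'}$. Choose $e\in\dcal$ with $e\subs Y'$. If $Z\in[e]^{\le\mu}$ and $\tup{N,a,Y}\in L_{Y'}$, then $\tup{N,a,Y\cup Z}\in\LL[Z]$. So lemma \ref{lm:part}(b), with $m=1$, gives $a'\subs a_1$ such that $\tup{M',a'}$ is a $\rho'$-witness for $\LL[Z]$. This proves the claim.

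\smallskip
Now take $a\in\dcal$ with $a\subs A$. Let $M$ be a model which contains $a$ and $\rho$, and which is closed under a function $\tup{b,\rho'}\mapsto e$ given by the claim. Applying the claim with $Z=e\cap M$, we see that $\tup{M,a}$ is a $\rho$-witness for $\LL$.
\end{proof}

\begin{proof}[Proof of theorem \ref{tm:unbal}]
Let $c:[\kappa]^2\to k+1$, where $n,k\ge1$, and assume \eqref{eq:none}. The proof of theorem \ref{tm:bal} gave a homogeneous set of type $\mu^2+n$ whose colour is in $\Sigma$. Hence $0\in\Sigma$. Let $\alpha<\kappa$. The cells in $\LL$ are $(0,\kappa)$-good, and $\LL$ has an $\alpha$-witness by lemma \ref{lm:witness}. So lemma \ref{lm:build} gives a $0$-homogeneous set of type $\mu^{1+\alpha}\ge\alpha$.
\end{proof}

It remains to obtain the ideals. For this we quote the main result of Eskew and Hayut.

\begin{btheorem}[{\cite[Main Theorem]{EsH}}]
Relative to a huge cardinal, it is consistent that GCH holds and for every regular cardinal $\nu$ there is a normal ideal $I$ on $\nu^+$ such that $\pcal(\nu^+)/I$ is isomorphic to the Boolean completion of $\Col(\nu,\nu^+)$.
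\end{btheorem}

\begin{proof}[Proof of theorem \ref{tm:main}]
The implications from left to right follow from corollary \ref{cor:zfc}. In (1), if $\alpha_i,\alpha_j\ge\oo^2+\omega$ for some $i\ne j$, we use its colouring with the two colours $i$ and $j$.

Work in the model of the Black Box Theorem, and let $\lambda$ be regular. The conditions of $\Col(\lambda,\lambda^+)$ whose domain is an ordinal form a dense copy of ${}^{<\lambda}\lambda^+$, and $\Col(\lambda^+,\lambda^{++})$ is $\lambda^+$-closed. So the ideals given for $\nu=\lambda$ and $\nu=\lambda^+$, together with GCH, yield $(*)_\lambda$. Now (2) follows from theorem \ref{tm:bal}. Each ordinal below $\oo^2+\omega$ is at most $\oo^2+n$ for some $n<\omega$, so (1) follows from theorem \ref{tm:unbal} with $\lambda=\omega$.
\end{proof}

\end{document}
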